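# The Approximability Threshold of Pure Equilibria in Polynomial Congestion Games

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, asymptotically in $d$, how well pure Nash equilibria of unweighted congestion games with polynomial costs of degree $d$ can be approximated in polynomial time. The answer is
$$\left[(1+o(1))\,\frac{d}{e\ln d}\right]^d,$$
the growth rate of the Bell numbers. A deterministic algorithm attains this factor, which is exponentially smaller than the Price of Anarchy. Conversely, improving the constant $1/e$ would give a subexponential-time algorithm for Sink-of-Verifiable-Line, contradicting cryptographic assumptions. The lower bound also covers weighted games, where it shows that the $d^{d+o(d)}$ guarantee of Giannakopoulos, Noarov and Schulz is optimal up to the $o(d)$ term.

Our main tool is an amplifier. It lets players with arbitrarily small costs dictate the strategies of players with large costs, in every approximate equilibrium, provided that what they dictate is the unique solution of a verifiable problem.

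## 1 Introduction

In a *congestion game*, each player selects a set of resources and pays for each of them an amount that grows with its number of users. Such games always have a pure Nash equilibrium [19], but finding one is PLS-complete [11], even for linear costs [2]. One therefore looks for a *$\rho$-approximate equilibrium*, a state in which no player can reduce her cost by more than a factor $\rho$.

Suppose that the costs are polynomials of degree at most $d$ with nonnegative coefficients. Then such a state can be found efficiently for a factor $\rho$ that depends only on $d$, even if the players have weights. The best general guarantee, due to Giannakopoulos, Noarov and Schulz [15], is $d^{d+o(d)}$. This is far above the factors for which equilibria exist, namely $1$ without weights and $d$ with weights [6].

As observed in [15], the existing analyses are limited by a quantity akin to the *Price of Anarchy* (PoA), the worst ratio between the total cost of an equilibrium and the optimum. This raises two questions. Is a factor of order $d^d$ necessary for every efficient algorithm? If so, is the PoA the true limit? Under a cryptographic assumption we answer the first question positively. For unweighted games we answer the second negatively and identify the true limit.

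### 1.1 Related Work

Chien and Sinclair [9] showed that approximate best-response dynamics converge quickly in symmetric games with bounded jumps in cost. For asymmetric unweighted games, Caragiannis, Fanelli, Gravin and Skopalik [7] obtained the factor $d^{O(d)}$ by processing players in order of decreasing cost. They later obtained $d^{2d+o(d)}$ for weighted games [8]. This was improved to $d^{d+o(d)}$ with randomization by Feldotto et al. [14], and deterministically in [15].

The closest predecessor of our algorithm is that of Skopalik and Ravindran Vijayalakshmi [21]. They run the algorithm of [7] with modified cost functions found by linear programming, and report improved factors for $d\le5$.

On the negative side, Skopalik and Vöcking [22] proved that approximate equilibria are PLS-complete for general cost functions. Their costs are too steep to be polynomials of constant degree. We know of no published hardness result for a constant degree and a constant factor $\rho>1$.

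Minimizing the total cost is better understood. Its optimal approximation ratio is the Bell number $B_{d+1}=[(1+o(1))\,d/(e\ln d)]^d$, by results of Makarychev and Sviridenko [16] and of Paccagnan and Gairing [17]. That lower bound does not transfer to equilibria, because the PoA is larger: it equals $[(1+o(1))\,d/\ln d]^d$, by Aland et al. [3].

### 1.2 Our Results and Techniques

Our source of hardness is Sink-of-Verifiable-Line (SVL) [1, 5], defined in Section 2.

**Main Theorem.** *For every $\varepsilon\in(0,1)$ and every sufficiently large fixed $d$, the following hold for unweighted congestion games of degree $d$.*

1. *A $[(1+\varepsilon)\,d/(e\ln d)]^d$-approximate equilibrium can be computed in deterministic polynomial time.*
2. *No polynomial-time algorithm computes a $[(1-\varepsilon)\,d/(e\ln d)]^d$-approximate equilibrium, unless SVL instances of size $\ell$ can be solved in time $2^{O(\ell^\eta)}$ for every $\eta>0$.*

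The two parts follow from Theorems 1 and 2. The construction of Bitansky, Paneth and Rosen [5] gives subexponentially hard SVL instances from subexponentially secure indistinguishability obfuscation and injective one-way functions.

Thus, up to a factor $e^{o(d)}$, approximating an equilibrium has the same threshold as approximating the social optimum. This threshold lies a factor $e^{d-o(d)}$ below the PoA.

Our reduction takes subexponential time and starts from a promise problem, so it does not prove PLS-hardness. For weighted games, part 2 and [15] place the threshold at $d^{d\pm o(d)}$. Its finer asymptotics remain open.

**The algorithm** uses the framework of [7, 21]. The new ingredient is an explicit modification of the costs that is asymptotically optimal.

**The lower bound** is the main contribution. Reductions such as [22] simulate a circuit by giving the players of each gate much larger costs than the players of the gates it feeds. Information then flows from large costs to small costs, and the difficulty is to carry it back. At degree $d$, one player changes the cost of another by a factor of at most $2^d$, which is well within the tolerance of our equilibria.

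In our amplifier, each player guesses a small part of an encoded solution. A wrong guess leads her through resources that are congested whatever the other players do. This congestion comes from random partitions, as in Feige [12] and [17].

For a sharp bound, the right guess must lead through resources that are entirely empty. We achieve this with an order on the players that depends on the unknown solution. Only earlier players who guess wrongly can obstruct a right guess. It then suffices to force a tiny fraction of the players from outside.

The algebraic tests that we need use standard PCP techniques. They are constructed in the Appendix.

## 2 Model and Notation

An *(unweighted) congestion game of degree $d$* has $n$ players and a finite set of resources. Each resource $e$ has a cost function $c_e$, a polynomial of degree at most $d$ with nonnegative rational coefficients. Each player has a family of *strategies*, which are sets of resources.

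A *state* $\mathbf s$ assigns a strategy $s_u$ to each player $u$. If $x_e(\mathbf s)$ is the number of users of $e$, then $u$ pays
$$C_u(\mathbf s)=\sum_{e\in s_u}c_e(x_e(\mathbf s)).$$
A *$\rho$-move* is a unilateral deviation that lowers the deviator's cost by a factor greater than $\rho$. A *$\rho$-equilibrium* is a state with no $\rho$-move. Weighted games replace the number of users by their total weight, so they include unweighted games.

For a group $R$ of players, let $C_R=\sum_{u\in R}C_u$. Let $z_e$ count the users of $e$ outside $R$. The *partial potential* of $R$ is
$$\Phi_R(\mathbf s)=\sum_e\sum_{j=z_e+1}^{x_e(\mathbf s)}c_e(j).$$
A move by a member of $R$ changes $\Phi_R$ by exactly the change in her cost [19]. Since $c_e(z+j)\ge(j/a)^dc_e(z+a)$ for $1\le j\le a$, we have
$$\Phi_R\le C_R\le(d+1)\Phi_R.\tag{1}$$

In running times, $d$ is a constant. We assume that each player can find a cheapest strategy under given nonnegative resource prices in polynomial time. This covers explicit games and network games.

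An instance of **SVL** consists of circuits $\mathrm{Succ}$ and $\mathrm{Ver}$, a string $x_0$, and an integer $T$ written in binary. Its size is denoted by $\ell$. Let $x_t=\mathrm{Succ}^t(x_0)$. It is promised that, for $0\le t\le T$, we have $\mathrm{Ver}(x,t)=1$ if and only if $x=x_t$. The task is to find $x_T$.

## 3 The Algorithm

Fix an integer $\Lambda\ge2$ and put $\theta=\sum_{j\ge0}\Lambda^{-j}(4\Lambda+j)^d$.

**Theorem 1.** *A $36(d+1)\theta$-equilibrium of a congestion game of degree $d$ can be computed in deterministic polynomial time.*

Comparison with an integral gives
$$\theta\le\Lambda^{4\Lambda+1}\int_0^\infty y^d\Lambda^{-y}\,dy=\frac{\Lambda^{4\Lambda+1}\,d!}{(\ln\Lambda)^{d+1}}.$$
For $\Lambda=\lceil d/\ln^2d\rceil$, the right side is $[(1+o(1))\,d/(e\ln d)]^d$. This yields part 1 of the Main Theorem.

### 3.1 The Modified Costs

Define
$$g_e(x)=\sum_{j\ge0}\Lambda^{-j}c_e(x+j).$$
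This is again a polynomial with nonnegative rational coefficients. For $x\ge1$,
$$g_e(x+1)\le\Lambda g_e(x),\qquad c_e(x)\le g_e(x)\le g_e(4\Lambda x)\le\theta c_e(x).\tag{2}$$
The last inequality uses $c_e(4\Lambda x+j)\le(4\Lambda+j)^dc_e(x)$.

We write $G_u$, $G_R$ and $\Psi_R$ for the costs and partial potentials of the *modified game*, whose cost functions are the $g_e$.

**Lemma 1.** *Let $\mathbf s$ and $\mathbf s'$ differ only on $R$, and let $\beta\ge0$. If $G_u(\mathbf s)\le2G_u(s'_u,\mathbf s_{-u})+\beta$ for all $u\in R$, then*
$$G_R(\mathbf s)\le4\theta\,C_R(\mathbf s')+2n\beta.$$

*Proof.* Let resource $e$ have $z$ users outside $R$. Let it have $a$ users from $R$ in $\mathbf s$, and $b$ in $\mathbf s'$. We claim that
$$2b\,g_e(z+a+1)\le\tfrac12a\,g_e(z+a)+2\theta b\,c_e(z+b).$$
If $a\ge4\Lambda b$, this follows from the first part of (2). Otherwise $z+a+1\le4\Lambda(z+b)$, and it follows from the second part. Summing the hypothesis over $R$ and the claim over all resources gives
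$$G_R(\mathbf s)\le\tfrac12G_R(\mathbf s)+2\theta C_R(\mathbf s')+n\beta.\qquad\square$$

### 3.2 Description of the Algorithm

Let $\sigma_u$ be the least cost that $u$ could pay if she were alone. Players with $\sigma_u=0$ take a free strategy and can be ignored. Set
$$\rho_0=12(d+1)\theta,\qquad\Delta=\theta^2n^{2d},\qquad b_i=(8n^2\Delta^2)^{1-i}\max_u\sigma_u.$$
Let $N_i=\{u:b_{i+1}<\sigma_u\le b_i\}$, so that $N_0$ is empty.

> **Algorithm 1.** Start each player $u$ on a strategy attaining $\sigma_u$. Run phases $i=0,1,\dots$, up to the last $i$ with $N_i\neq\emptyset$. In phase $i$, repeat the following steps until neither applies.
>
> - If some $u\in N_{i+1}$ has a $2$-move in the modified game, let her best-respond in the modified game.
> - If some $u\in N_i$ has a $\rho_0$-move in the original game, let her best-respond in the original game.

Every strategy chosen by $u$ costs at most $\theta n^d\sigma_u$ when it is chosen. Hence it satisfies
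$$\sum_{e\in s_u}g_e(n)\le\Delta\sigma_u.\tag{3}$$

### 3.3 Running Time and Approximation Factor

By (2), a move of the second kind lowers the modified potential by at least $\rho_0-\theta\ge8(d+1)\theta$ times the mover's new original cost. A move of the first kind lowers it by at least $\sigma_u$. So every move in phase $i$ lowers it by at least $b_{i+2}$. By (3), the total decrease in that phase is at most $n\Delta b_i$. There are polynomially many phases, so the algorithm runs in polynomial time.

**Lemma 2.** *Every player $u$ who moves in a phase $i\ge1$ has $\sigma_u\le2n\Delta b_{i+1}$.*

*Proof.* This is clear for $u\in N_{i+1}$. Let $\mathbf s$ and $\mathbf s'$ be the states before and after the phase. Let $R$ consist of $N_{i+1}$ and the movers from $N_i$, and put $\beta=\Delta b_{i+1}$. The hypothesis of Lemma 1 holds on $N_i$ because phase $i-1$ has ended, and on $N_{i+1}$ by (3).

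Let $X$ be the sum, over the movers from $N_i$, of their original costs just after their last moves. Evaluate $\Phi_R(\mathbf s')$ by inserting the players of $R$ one at a time: first those who did not move, then the others in order of their last moves. This gives $\Phi_R(\mathbf s')\le X+n\beta$. By Lemma 1 and (1),
$$8(d+1)\theta X\le\Psi_R(\mathbf s)\le G_R(\mathbf s)\le4(d+1)\theta(X+n\beta)+2n\beta.$$
Thus $X\le2n\beta$. Every mover $u\in N_i$ has $\sigma_u\le X$. $\square$

*Proof of Theorem 1.* A player $u\in N_i$ has no $\rho_0$-move at the end of phase $i$, and she never moves again. The resources whose loads differ between that state and the final one lie in at most $2n$ strategies of later movers. By Lemma 2 and (3), the cost to $u$ of any strategy therefore changes by at most
$$4n^2\Delta^2b_{i+2}=b_{i+1}/2<\sigma_u/2.$$
Every strategy costs her at least $\sigma_u$, so she has no $3\rho_0$-move in the final state. $\square$

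## 4 The Lower Bound

**Theorem 2.** *Fix $\eta>0$ and integers $2\le k\le d$ such that*
$$\rho:=\frac{k^{d-k}}{512\cdot16^k}\ge1.$$
*An SVL instance of size $\ell$ can be transformed in time $2^{O(\ell^\eta)}$ into an explicit unweighted congestion game with costs $c_e(x)=a_ex^d$, such that $x_T$ can be read off from every $\rho$-equilibrium.*

For $k=\lceil d/\ln d\rceil$ we have $(16k)^k=e^{(1+o(1))d}$, and so $\rho=[(1+o(1))\,d/(e\ln d)]^d$. This yields part 2 of the Main Theorem.

In this section, *equilibrium* means $\rho$-equilibrium, and a *constant* may depend on $d$, $k$ and $\eta$. We call $a_e$ the *coefficient* of resource $e$.

### 4.1 Local Tests

We encode the points of the line as polynomials. The following lemma is proved in the Appendix. In it and below, *low-degree* means of total degree at most $r$.

**Lemma 3.** *There are a constant $r\ge5/\eta$ and a field $\mathbb F$ of constant prime order $p\ge20r$ such that every SVL instance has the following objects. Here $\nu=\Theta(\ell^{5/r})$, and all the objects are computable in time $2^{O(\nu)}$.*

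*First, for all $t$ and $x$ there is a low-degree polynomial $f_{t,x}:\mathbb F^\nu\to\mathbb F$ whose values at certain fixed points are the bits of $x$. Write $f_t=f_{t,x_t}$. A **literal** is a pair $(y,Q)$ with $y\in\mathbb F^\nu$ and $Q\subseteq\mathbb F$. It is **true** for $t$ if $f_t(y)\in Q$.*

*Second, for every constant $\delta>0$ there are constants $A$ and $R$ such that each literal has a **test** of the following form.*

- *There is a set $V$ of questions. Each $v\in V$ has a list $D(v)$ of points, of the same constant length. A low-degree polynomial $P$ determines an answer $P|_v\in[A]$, which depends only on its restriction to the span of $D(v)$.*
- *There is a distribution on pairs $(v,w)$, with $v$ uniform in $V$ and $w$ uniform in $(\mathbb F^\nu)^R$. The points of $w$ lie in the span of $D(v)$. Each answer $a$ to $v$ has a projection $a(w)\in\mathbb F^R$, and $P|_v(w)=P(w)$.*
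- *Each question has a nonempty set of **admissible** answers. This is the only part of the test that depends on $t$.*

*For $t\le T$, the test has two properties.*

1. *If the literal is true, then $f_t|_v$ is admissible for every $v$.*
2. *If it is false, then for all maps $v\mapsto a_v$ and $w\mapsto b_w$,*
$$\Pr[\,a_v\text{ is admissible and }a_v(w)=b_w\,]\le\delta.$$

We use two tests for each literal. The *coarse test* has error $\delta_1=16^{-k}k^{-2k-2}$. The *fine test* has error $\delta_2$, which will be the last constant chosen. From now on, $V$ and $A$ refer to the coarse test and $R$ to the fine test.

A *token* is a pair $(v,a)\in V\times[A]$, as in the graph of Feige et al. [13]. To draw a random *conflict set*, draw $w$ from the coarse test. Then draw $v_1,\dots,v_k$ independently conditional on $w$, and a uniformly random map $h$ from projections to $[k]$. Set
$$H=\{(v_j,a):j\in[k],\ h(a(w))=j\}.$$
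Each token lies in $H$ with probability $1/|V|$. Moreover, $H$ contains exactly one token of the form $(v,f_t|_v)$, because all these tokens have the same projection $f_t(w)$. For a false literal, on the other hand, large intersections cannot be avoided.

**Lemma 4.** *Suppose the literal is false. Let $I$ be a random set of admissible tokens, independent of $H$, with $\mathbb E|I|\ge|V|/8$. Then $\mathbb E|I\cap H|^d\ge256\rho$.*

*Proof.* Let $I_v$ be the list of answers to $v$ in $I$. Let $X_j$ count the answers $a\in I_{v_j}$ with $h(a(w))=j$, so that $|I\cap H|=\sum_jX_j$. Call a list *long* if it has more than $k^2$ entries.

If the long lists contain at least $|V|/16$ tokens in expectation, then Jensen's inequality gives
$$\mathbb EX_1^d\ge\mathbb E(|I_{v_1}|/k)^d\ge k^{d-2}/16\ge256\rho.$$

Otherwise delete the long lists, which leaves $\mathbb E|I_v|\ge1/16$. The $X_j$ are integers and $d\ge k$, so the AM–GM inequality gives $(\sum_jX_j)^d\ge k^d\prod_jX_j$. The average of $\prod_jX_j$ over $h$ is $k^{-k}$ times the number of tuples in $I_{v_1}\times\dots\times I_{v_k}$ with distinct projections.

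By conditional independence and Jensen's inequality, the expected number of all tuples is at least $16^{-k}$. Fix two of the lists and a position in each. The two entries exist and have equal projections with probability at most $\delta_1$. This follows from property 2, since the second entry defines a randomized map $w\mapsto b_w$.

The expected number of tuples with a repeated projection is therefore at most $\binom k2k^{2k}\delta_1\le16^{-k}/2$. Hence $\mathbb E|I\cap H|^d\ge k^{d-k}16^{-k}/2=256\rho$. $\square$

### 4.2 Registers and Gates

Set
$$F_1=10\rho(kA+1)^d,\qquad F_2=2^{d+3}\rho F_1,$$
and fix an integer $W$ with $W^d\ge16F_2+2^{d+7}\rho^6$.

A *register* is a set of players divided into groups of size $W$. Each of their strategies carries a *value*. The register *holds* a value if, in all but at most a $(2W)^{-d}$ fraction of the groups, every member plays that value. In a given state it may hold no value.

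Consider a register with $J$ groups and a set $Z$ of values. A *wire* of *strength* $\alpha$ for $Z$, leading to a player $u$, has one new resource for each group. This resource has coefficient $\alpha/(JW^d)$. It belongs to the strategies of the group's members that have a value in $Z$, and to specified strategies of $u$. Three facts follow directly.

- If the register holds a value in $Z$, the wire is *on* and costs $u$ at least $\alpha/2$.
- If it holds a value outside $Z$, the wire is *off* and costs $u$ at most $2\alpha/W^d$.
- In every state, the wire costs $u$ at most $2^d\alpha$, and costs each member at most $2^d\alpha/J$.

A *gate* is a register with one group. It has a *budget* $\beta>0$, which bounds what any strategy of a member can pay for outgoing wires. Each member has her own incoming wires.

**Logic gates.** A logic gate computes a function of at most three input gates, whose values lie in $\mathbb F$. A member's strategies are the partial assignments to the inputs that determine the function. Each carries the value it determines. For every input it assigns, it contains a wire of strength $5\rho\beta$ for the other values of that input.

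**Lemma 5.** *In equilibrium, if the inputs that hold values already determine the function, then the logic gate holds the resulting value.*

*Proof.* The strategy that assigns exactly those values costs at most $\beta+30\rho\beta/W^d\le2\beta$. A strategy with another output contradicts one of them, so it costs at least $5\rho\beta/2$. $\square$

This three-valued behaviour is similar to that of Pure-Circuit [10]. We also need to read registers that may hold no value.

**Detectors.** For a register and $c\in\{0,1\}$, let $D_c$ be the cost to its recipient of a wire of strength $1$ for the values other than $c$. For $j\in\{1,2,3\}$, put $\tau_j=(4\rho^2)^{j-4}2^{-d}$.

The *level-$j$ detector for $c$* is a gate with two strategies. The strategy *yes* contains such a wire, of strength $\beta/\tau_j$. The strategy *no* contains a private resource with coefficient $3\rho\beta$.

**Lemma 6.** *The following hold in equilibrium.*

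1. *If the register holds $c$, then all detectors for $c$ hold yes and all detectors for $1-c$ hold no.*
2. *If $j\le2$ and the level-$j$ detector for $c$ does not hold no, then the higher-level detectors for $c$ hold yes and all detectors for $1-c$ hold no.*

*Proof.* Comparing the two strategies shows that a level-$j$ detector holds yes if $D_c\le\tau_j$, and holds no if $D_c>4\rho^2\tau_j$. The hypothesis of part 1 gives $D_c\le2/W^d\le\tau_1$. The hypothesis of part 2 gives $D_c\le\tau_{j+1}$.

Every member of the register plays a value different from at least one of $0$ and $1$. By convexity, $D_0+D_1>2\cdot2^{-d}$. In both cases, therefore, $D_{1-c}>2^{-d}=4\rho^2\tau_3$. $\square$

### 4.3 Description of the Amplifier

A logic gate needs stronger wires coming in than it can send out. The amplifier reverses this.

**Theorem 3 (Amplifier).** *For every $y^*\in\mathbb F^\nu$ and $\alpha>0$, one can construct a gadget with $2^{O(\nu)}$ players and resources, and a constant number of strategies per player. Its only connections to the rest of the game are the following.*

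- *It has an output register, from which wires of total strength at most $\alpha$ may leave.*
- *It receives wires of total strength at most $\alpha/2$ from input registers indexed by $y\in\mathbb F^\nu$.*
- *It receives wires of total strength $O(\alpha)$ from control gates. Each control gate is associated with a bit computable from $t$ in time $2^{O(\nu)}$.*

*Consider an equilibrium and an index $t\le T$. If the control gates hold their bits for $t$, and each input register $y$ holds $f_t(y)$, then the output register holds $f_t(y^*)$.*

The construction uses large constants $q$ and $L$, fixed at the end of this subsection. Put $M=4q$ and $N=2qA$.

**Clusters.** A *helper* is a pair $(w,Y)$ with $w\in(\mathbb F^\nu)^R$ and $Y\subseteq\mathbb F^R$. The gadget contains a tree of *clusters*, with all leaves at depth $L$. Each non-leaf cluster has one child for every triple consisting of:

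- an index $i\in[M]$;
- a list $z_{-i}$ of helpers, indexed by $[M]\setminus\{i\}$;
- a literal, called the literal of the child.

**Players.** A cluster has one player for every combination of the following data:

- a list of helpers $z_i=(w_i,Y_i)$, for $i\in[M]$, and a point $y_0\in\mathbb F^\nu$;
- in the root, an index in $[W]$;
- in any other cluster, $N$ tokens $(v_j,a_j)$ of the coarse test of its literal, and one question $v$ of the fine test.

The root is the output register. Its groups consist of players who differ only in their index.

Each cluster has a *mass*, which is divided equally into budgets $\beta_u$ for its players. The root has mass $\mu=2^dW\alpha$, so a root player pays at most $\beta_u$ for outgoing wires. The other masses are defined below.

**Views.** The *generators* of a player are $y_0$, the points of her helpers, the points in the lists $D(\cdot)$ of all her questions, and, in the root, $y^*$. A *view* is the restriction of a low-degree polynomial to their span.

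Let $\Xi$ be the set of coefficient vectors for these generators in which $y_0$ has a nonzero coefficient. It is the same for all players of a cluster. Write $y_u(\xi)$ for the linear combination given by $\xi\in\Xi$. By the Schwartz–Zippel lemma, distinct views differ at $y_u(\xi)$ for at least $9/10$ of the vectors $\xi\in\Xi$.

Under a view $P$, a helper $(w,Y)$ is *correct* if $P(w)\in Y$, and a token $(v_j,a_j)$ is *correct* if $P|_{v_j}=a_j$. A player is a *seed* under $P$ if any of the following holds:

- she belongs to a leaf;
- she has at most $q$ correct helpers;
- she is outside the root and has at most $q$ correct tokens.

A *family* consists of the players of a cluster who differ only in the sets $Y_i$, the answers $a_j$ and the index. They have the same views. Under any view, the numbers of correct helpers and of correct tokens of a random member are binomial with mean $2q$. By Chernoff's bound, at most a $2e^{-q/4}$ fraction of a non-leaf family are seeds.

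**Strategies.** A strategy specifies a view $P$ and *claims* $q$ of the player's $M$ helper positions. In the root, its value is $P(y^*)$. Outside the root, it also claims $q$ of her $N$ token positions and specifies a binary *flag*.

For each $t$ and $P$, exactly one strategy is *allowed*. It is defined as follows, with ties broken by position.

- It claims correct helpers before other helpers.
- It claims correct admissible tokens first, then other admissible tokens, then the rest.
- Its flag is set exactly when $P|_v$ is admissible in the fine test.

A strategy *yields* to a helper $(w,Y)$ if its flag is set and $P(w)\in Y$. We use this notion only when $w$ lies in the span of $D(v)$.

**Probes.** Let $u$ belong to a non-leaf cluster. For every $i\in[M]$, $\xi\in\Xi$ and $Q\subseteq\mathbb F$, she has a *probe* into the child indexed by $i$, her list $z_{-i}$, and the literal $(y_u(\xi),Q)$. The *weight* of the probe is
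$$\frac{\beta_u}{8q\,|\Xi|\,2^p}.\tag{4}$$
The probe has one new resource for each outcome of the following experiment. The coefficient of this resource is the weight times the probability of the outcome.

> Choose $j\in[N]$ uniformly. Choose the data of a player of the child, leaving her $j$-th token blank. Her fine question $v$ is drawn conditional on $w_i$, and her other data are uniform and independent. Finally, draw an independent conflict set $H$.

The resource belongs to the following strategies:

- the strategies of $u$ that claim helper position $i$ and have $P(y_u(\xi))\in Q$;
- for each player obtained by filling the blank with a token of $H$, her strategies that claim token position $j$ and do not yield to $z_i$.

It therefore has at most $kA+1$ possible users.

The mass of a child is the total weight of the probes into it. All the probes of $u$ together weigh $\beta_u/2$. Hence the clusters at depth $j$ have total mass $2^{-j}\mu$.

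For fixed $\xi$ and fixed other data, the map $y_0\mapsto y_u(\xi)$ is a bijection. Consequently,
$$\text{the helper }z_i\text{ is uniformly distributed among the probes into any given child.}\tag{5}$$

We now bound the total coefficient of the probe resources in one strategy of $u$. Her own probes contribute at most $\beta_u/16$. Suppose her cluster is not the root and has $n'$ players. Choose a random probe into it and run the experiment. By (5), the question $v$ is uniform. The resulting resource thus lies in her strategy with probability at most
$$\frac qN\cdot\frac{|V|A}{n'}\cdot\frac1{|V|}=\frac1{2n'}.$$
So the probes into her cluster contribute at most $\beta_u/2$.

**Control wires.** Every strategy of a cluster player $u$ contains its own wire of strength $F_2\beta_u$ from a control gate. The wire is to be on exactly when the strategy is not allowed for $t$. These wires have total strength $O(\alpha)$.

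**Pushers.** Each family has a gate, its *pusher*. A member of the pusher has one strategy for each view of the family, and that view is its value. For every $\xi\in\Xi$ and $c\in\mathbb F$ we add two kinds of wires.

- Each player $u$ of the family receives a wire of strength $F_1\beta_u/|\Xi|$ from the pusher. It is for the views $P$ under which $u$ is a seed and $P(y_u(\xi))\ne c$.
- Each member of the pusher receives a wire of strength $5\rho\beta'/|\Xi|$ from input register $y_u(\xi)$, where $\beta'$ is the pusher's budget. It is for the values other than $c$.

In both cases, the wire lies in those strategies of its recipient whose view has value $c$ at $y_u(\xi)$.

A pusher strategy pays only for wires to players who are seeds under its view. We may therefore take $\beta'$ to be $2^dpF_1$ times the total budget of the family, multiplied by $2e^{-q/4}$ outside the leaves. The total strength drawn from the input registers is then at most
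$$5\cdot4^d\rho\,p^2W^2F_1\left(4e^{-q/4}+2^{-L}\right)\alpha.$$
Choose $q$ and $L$ so that this is at most $\alpha/2$ and $e^{-q/4}\le1/8$. These choices do not depend on $\delta_2$.

### 4.4 Analysis of the Amplifier

Fix an equilibrium satisfying the hypotheses of Theorem 3. From now on, *correct* and *seed* refer to the view $f_t$. The *honest strategy* of a cluster player is her allowed strategy with this view. She is *honest* if she plays it.

**Lemma 7.** *Every cluster player uses an allowed strategy, every pusher holds the view $f_t$, and every seed is honest.*

*Proof.* Any strategy of a cluster player $u$ pays at most $2(kA+1)^d\beta_u$ for probe resources and outgoing wires, and at most $2^dF_1\beta_u$ for pusher wires. A control wire that is off costs at most $\beta_u/8$. So an allowed strategy costs less than $2^{d+2}F_1\beta_u$. Any other strategy costs at least $F_2\beta_u/2=\rho\,2^{d+2}F_1\beta_u$.

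For a member of a pusher, the view $f_t$ costs at most $2\beta'$. Any other view costs at least $\frac9{10}\cdot\frac52\rho\beta'>2\rho\beta'$.

For a seed, the honest strategy now costs at most $3(kA+1)^d\beta_u$. Any other view costs at least $\frac9{20}F_1\beta_u=\frac92\rho(kA+1)^d\beta_u$. $\square$

Next we show that wrong views are expensive for nearly all players.

**Lemma 8.** *Let $\gamma=160M\delta_2$. Each non-leaf cluster has a set of **exceptional** players, forming at most a $\gamma$ fraction of it, such that every dishonest non-exceptional player $u$ pays at least $4\rho\beta_u$.*

*Proof.* Consider a child whose literal is false. Given $w$, draw one of its players with $v$ conditional on $w$ and all other data uniform. Let $\pi_w(b)$ be the probability that her flag is set and her view has $P(w)=b$. Property 2 of the fine test gives $\mathbb E_w\max_b\pi_w(b)\le\delta_2$.

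She yields to $(w,Y)$ with probability $\sum_{b\in Y}\pi_w(b)$. Call the helper *weak* for this child if the sum exceeds $5/8$. For uniform $Y$, the sum has mean at most $1/2$ and variance at most $\frac14\max_b\pi_w(b)$. By Chebyshev's inequality, at most a $16\delta_2$ fraction of all helpers are weak.

Now take a probe into this child whose helper is not weak. Every question has an admissible answer, so the random player has at least $q$ admissible tokens with probability at least $1-e^{-q/4}\ge7/8$. With probability at least $1/4$, therefore, she claims $q$ admissible tokens and does not yield.

In the probe's experiment, let $I$ be the set of admissible tokens that fill the blank to give a player who claims position $j$ and does not yield. Then $I$ is independent of $H$, and
$$\mathbb E|I|\ge|V|A\cdot\frac14\cdot\frac qN=\frac{|V|}8.$$
By Lemma 4, the probe costs at least $256\rho$ times its weight.

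Call $u$ exceptional if, for some $i$, more than $1/10$ of the pairs $(\xi,Q)$ lead to a false child for which $z_i$ is weak. By (5), Markov's inequality and a union bound over $i$, at most a $160M\delta_2$ fraction of the cluster is exceptional.

Finally, let $u$ be non-exceptional with a wrong view $P$. At least $9/40$ of the pairs $(\xi,Q)$ have $P(y_u(\xi))\in Q$ and $f_t(y_u(\xi))\notin Q$. For each of her $q$ claimed helpers, at least $9/40-1/10=1/8$ of the pairs thus give an expensive probe that she uses. By (4), she pays at least $256\rho\beta_u/64=4\rho\beta_u$. $\square$

We now define the order on the players. The root is *relevant*. A child is *relevant* if its parent is relevant, its literal is true, and its list $z_{-i}$ has at least $q$ correct helpers. A player is relevant if her cluster is.

The root has the empty *address*. If the list of a child has $j$ correct helpers, its address is that of its parent followed by $j+\frac12$. The *stamp* of a player is the address of her cluster, followed by her number of correct helpers and then her number of correct tokens. In the root, this last number is zero.

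We order stamps lexicographically. There are at most
$$S=(L+1)(M+1)^{L+1}(N+1)$$
stamps, and $S$ does not depend on $\delta_2$.

**Lemma 9 (Key Property).** *Let $u$ be a relevant non-seed, and let $e$ be a probe resource in her honest strategy. Every other possible user of $e$ is relevant, has a smaller stamp than $u$, and does not have $e$ in her honest strategy.*

*Proof.* Suppose first that $e$ belongs to a probe of $u$. Then the probe's helper is correct and the child's literal is true. If $u$ has $j>q$ correct helpers, then $z_{-i}$ has $j-1\ge q$. So the child is relevant and its address ends in $j-\frac12$, which makes all its players earlier than $u$. Their honest strategies have the flag set. These strategies yield to the correct helper, and so avoid $e$.

Suppose instead that $e$ belongs to a probe into the cluster of $u$. Her honest strategy has the flag set and does not yield, so the probe's helper is incorrect. The owner of the probe therefore has exactly as many correct helpers as $z_{-i}$, say $j\ge q$. Her honest strategy claims only correct helpers, so it avoids $e$. She is relevant, and she is earlier than $u$ because $j<j+\frac12$.

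The remaining possible users differ from $u$ only in the token that fills the blank. Correct tokens are admissible in this cluster and $u$ has more than $q$ of them, so she claims only correct tokens. Her token in the blank is thus the unique correct token of $H$.

Each of the other players consequently has one correct token fewer than $u$, and is earlier. She still has at least $q$ correct tokens. Her honest strategy therefore does not claim the position of the blank, and avoids $e$. $\square$

*Proof of Theorem 3.* Let $u$ be relevant and dishonest. By Lemma 7, she is not a seed. Let $E_u$ be what she would pay, after switching to her honest strategy, for those of its probe resources that have other users. The rest of that strategy costs at most $2\beta_u$, by the coefficient bounds of Section 4.3 and because its incoming wires are off. Hence
$$C_u\le\rho(2\beta_u+E_u).$$
If she is not exceptional, then $2\rho\beta_u\le C_u/2$ by Lemma 8, and so $C_u\le2\rho E_u$.

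Let $K_j$ be the total cost of the relevant dishonest players who have one of the first $j$ stamps. A resource with $x\ge1$ other users contributes $a_e(x+1)^d\le2^da_ex^d$ to $E_u$. Each of those users currently pays at least $a_ex^d$ for it. By Lemma 9, they are relevant, dishonest and earlier than $u$. The same lemma shows that no resource contributes to $E_u$ for two different players.

The sum of $E_u$ over the $j$-th stamp is therefore at most $2^dK_{j-1}$. The exceptional players have total budget at most $2\gamma\mu$. Thus
$$K_j\le(1+2^{d+1}\rho)K_{j-1}+4\rho\gamma\mu,\qquad K_0=0,$$
and so $K_S\le4\rho\gamma\mu\,(2+2^{d+1}\rho)^S$.

By Lemma 8, the fraction of dishonest players in the root is at most
$$\gamma+\frac{K_S}{4\rho\mu}\le160M\delta_2\left[1+(2+2^{d+1}\rho)^S\right].$$
None of $M$, $S$ and $W$ depends on $\delta_2$. Choose $\delta_2$ so that this fraction is at most $(2W)^{-d}/W$. Then all but at most a $(2W)^{-d}$ fraction of the root's groups are entirely honest, and the root holds $f_t(y^*)$. $\square$

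### 4.5 Proof of Theorem 2

Let $m$ be the number of bits of $T$. The game stores a position on the line, using one *tower* of amplifiers for each bit. All circuits below are made of logic gates.

**The towers.** Start with $t_0=0$ and $U_0=x_0$. For $i=1,\dots,m$, build the following parts.

1. A circuit computes the target $t_i^+=t_{i-1}+2^{m-i}$ and the control bits for this index.
2. Tower $i$ is a stack of stages, all governed by these control bits. A stage has one amplifier for each point whose value is read from it. The outputs of each stage are the inputs of the stage above.
3. Each top register that represents a bit of $x$ is read by all six detectors. The level-$3$ detectors for the value $1$ spell a string $X_i$.
4. For $j=1,2$, a gate $O_{i,j}$ computes the conjunction of three conditions:
   - $t_i^+\le T$;
   - $\mathrm{Ver}(X_i,t_i^+)=1$;
   - at every bit position, one of the two level-$j$ detectors says yes.

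   It is built from binary AND and OR gates, so it holds $0$ whenever some conjunct holds $0$.
5. Set $(t_i,U_i)=(t_i^+,X_i)$ if $O_{i,1}=1$, and $(t_i,U_i)=(t_{i-1},U_{i-1})$ otherwise.

Finally, a *driver* circuit computes, for every $i$,
$$Z_i=\begin{cases}X_i&\text{if }O_{i,2}=1,\\ \mathrm{Succ}(U_m)&\text{otherwise.}\end{cases}$$
It then computes all values of $f_{t_i^+,Z_i}$. These are the inputs of the bottom stage of tower $i$. Each bit of a selection, here and in step 5, is computed by a single three-input gate.

**Budgets and size.** Give each output gate of the driver the budget $2^d$, which suffices for outgoing wires of total strength $1$. Once those wires are removed, the flow of information is acyclic. We can therefore assign the other budgets backwards, treating first the driver and then $i=m,\dots,1$.

Every other logic gate or detector gets the budget $1$ plus $2^d$ times its outgoing strength. On reaching a tower, we know the total strength leaving its top. By Theorem 3, each additional stage at least halves the strength needed from below. We add stages until it is at most $1$.

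There are $2^{O(\nu)}$ gates outside the towers. Each of them increases the total strength by at most a constant factor. So does each tower together with its control wires, because its strengths decay geometrically. The logarithm of the total strength is therefore $2^{O(\nu)}$, and so is the height of each tower.

Each gate or stage lengthens a common denominator of the coefficients by at most $2^{O(\nu)}$ bits. The whole game is thus constructed in time $2^{O(\nu)}=2^{O(\ell^\eta)}$.

**Correctness.** Fix an equilibrium, and suppose that the gates for $t_{i-1}$ hold values. Then the gates for $t_i^+$ and for its control bits hold the right values. We make three observations.

(a) *If $O_{i,2}$ does not hold $0$, then $t_i^+\le T$ and $X_i$ holds $x_{t_i^+}$.* At every position, some level-$2$ detector does not hold no. By Lemma 6, $X_i$ holds a string. The gates for the other two conditions therefore hold values, and both must be $1$. The SVL promise identifies the string.

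(b) *If $O_{i,1}$ does not hold $0$, then $O_{i,2}$ holds $1$.* By Lemma 6, $X_i$ holds a string and every position has a level-$2$ detector that holds yes. The other two conditions hold $1$, as in (a).

(c) *If $t_i^+\le T$ and $Z_i$ holds $x_{t_i^+}$, then $O_{i,1}$ holds $1$.* Apply Theorem 3 to the stages from bottom to top, and then part 1 of Lemma 6.

Suppose $O_{i,1}$ does not hold $0$. By (b), (a) and Lemma 5, $Z_i$ holds $x_{t_i^+}$, whatever the gates for $\mathrm{Succ}(U_m)$ do. By (c), $O_{i,1}$ then holds $1$. So $O_{i,1}$ always holds a value. By induction on $i$, the gates for $t_i$ hold an index at most $T$, and $U_i$ holds $x_{t_i}$.

Suppose now that $t_m<T$. Then some $O_{i,1}$ holds $0$. For the largest such $i$ we have $t_i^+=t_m+1\le T$, so $\mathrm{Succ}(U_m)$ holds $x_{t_i^+}$.

By (a), either $O_{i,2}$ holds $0$, or $X_i$ also holds $x_{t_i^+}$. In both cases, Lemma 5 shows that $Z_i$ holds this string. By (c), $O_{i,1}$ holds $1$, a contradiction. Hence $t_m=T$, and $U_m$ holds $x_T$. $\square$

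## Appendix

## A Proof of Lemma 3

We use two published theorems.

**Low-degree test [20].** For each $r$ there is an $\epsilon_0>0$ such that the following holds for every prime $p>2r$. Let $b:\mathbb F_p^\nu\to\mathbb F_p$, and choose $y,y'$ uniformly. Suppose that the values $b(y+jy')$, for $j=0,\dots,r+1$, fail to fit a polynomial of degree at most $r$ in $j$ with probability $\epsilon\le\epsilon_0$. Then $b$ differs from some polynomial of total degree at most $r$ on at most a $2\epsilon$ fraction of the points.

**Parallel repetition [18].** Suppose a two-prover one-round game has value at most $1-\epsilon$. Then its $R$-fold parallel repetition has value at most $(1-\epsilon')^R$, where $\epsilon'>0$ depends only on $\epsilon$ and on the sizes of the answer sets.

### A.1 The Encoding

We use a tensor version of the Hadamard encoding of [4]. Take $r=\lceil5/\eta\rceil$ and a prime $p\ge20r$. Let $I=[m_0]^r$, for a sufficiently large $m_0=\Theta(\ell^{1/r})$.

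Let $a\in\mathbb F^I$ list the constant $1$ (at an index $o$), the inputs $x$ and $t$, and the gate values of $\mathrm{Ver}(x,t)$, padded with zeros. We require that the inputs are bits, the gates are evaluated correctly, the second input is $t$, the output is $1$, and the padding is zero. Given $a_o=1$, these conditions can be written as
$$\sum_{i,j\in I}E_{cij}\,a_ia_j=\lambda_c(t)\qquad(c\in I),$$
where the tensor $E$ does not depend on $t$. For $t\le T$, the SVL promise makes the solution with $a_o=1$ unique.

Let $Z=E\otimes a\otimes a\in\mathbb F^{I^5}$, and identify $I^5$ with $([m_0]^5)^r$. For $\pi\in(\mathbb F^{m_0})^r$, write $\hat\pi=\pi_1\otimes\dots\otimes\pi_r$. Define $\hat\psi$ in the same way for $\psi\in(\mathbb F^{m_0^5})^r$. Set
$$f_{t,x}(\pi,\psi)=\langle a,\hat\pi\rangle+\langle Z,\hat\psi\rangle.$$
This is a low-degree polynomial in $\nu=r(m_0+m_0^5)$ variables. Each $a_i$ is its value at a fixed point.

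### A.2 The Verifier

Given $t$ and a low-degree polynomial $f$, the verifier checks each of the following identities at uniformly random arguments.

1. $f(\pi,\psi)=f(\pi,0)+f(0,\psi)$, and both summands are additive in each of their $r$ blocks.
2. $a_o=1$.
3. $\langle Z,\hat\pi^1\otimes\dots\otimes\hat\pi^5\rangle=\langle E,\hat\pi^1\otimes\hat\pi^2\otimes\hat\pi^3\rangle\,\langle a,\hat\pi^4\rangle\,\langle a,\hat\pi^5\rangle$.
4. $\sum_{c,i,j}\hat\pi_cZ_{cijij}=\langle\lambda(t),\hat\pi\rangle$.

In checks 2–4, each linear expression in $a$ or $Z$ is read as a single value of $f$. This is possible in check 4 because the coefficient of $Z_{ciji'j'}$ is $\hat\pi_c\,\mathbf 1[i=i']\,\mathbf 1[j=j']$, which is a product over the $r$ blocks. The verifier thus reads a constant number of points, and these do not depend on $t$.

It always accepts $f_t$. Conversely, suppose that all the identities hold everywhere. Since $p$ is prime, check 1 shows that $f$ has the displayed form for some $a$ and $Z$. Checks 2–4 then give $f=f_t$.

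Each identity has degree at most $5r$ in the random arguments. So every other low-degree polynomial is accepted with probability at most $5r/p\le1/4$.

### A.3 The Tests

Fix a literal $(y,Q)$. A basic question $v$ consists of the verifier's random choices, a uniform $c_0\in\mathbb F$, and uniform $u_1,u_2\in\mathbb F^\nu$. The list $D(v)$ consists of $u_1$, $u_2$, $y$ and the points read by the verifier. Let $\kappa$ be its length.

An answer is a function $\mathbb F^\kappa\to\mathbb F$, and $P|_v$ is the function $\xi\mapsto P(\xi\cdot D(v))$. The admissible answers are:

- the constant function $c_0$;
- the answers $P|_v$, where $P$ is low-degree, passes the verifier on these random choices, and has $P(y)\in Q$.

Let $w=\xi\cdot D(v)$, where $\xi$ is uniform subject to $(\xi_1,\xi_2)\ne0$. Then $w$ is uniform in $\mathbb F^\nu$. The projection of an answer is its value at the first coefficient vector that represents $w$. For admissible answers, all such vectors give the same value.

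Property 1 is immediate. For property 2, suppose the literal is false and that maps $v\mapsto a_v$ and $w\mapsto b_w$ succeed with probability at least $1-\epsilon$. Here $\epsilon$ is a sufficiently small constant depending on $r$.

Choose $\xi$ and $\xi'$ uniformly, subject to $(\xi_1,\xi_2)$ and $(\xi'_1,\xi'_2)$ being linearly independent. The points $(\xi+j\xi')\cdot D(v)$, for $j=0,\dots,r+1$, form a uniformly random arithmetic progression. Each of them, jointly with $v$, is distributed as in the test. Hence $b$ fails the low-degree test with probability at most $(r+2)\epsilon$. It is therefore within relative distance $2(r+2)\epsilon$ of a low-degree polynomial $f$.

With probability at least $1-(2r+5)\epsilon$, the answer $a_v$ is thus admissible and agrees with $f$ at $w$. An admissible answer other than $f|_v$ disagrees with $f$ at $w$ with probability at least $1/2$. So $f|_v$ is admissible with probability at least $1-2(2r+5)\epsilon>1/2$.

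However, the literal is false, so either $f\ne f_t$ or $f(y)\notin Q$. Then $f|_v$ is admissible with probability at most $1/4+1/p<1/2$, a contradiction.

The basic test therefore has value at most $1-\epsilon$ for every false literal. Its answer sets have constant size. By parallel repetition, a constant number $R$ of copies reduces the value to at most $\delta$. In the repeated test we concatenate the lists $D(v)$, and call an answer admissible if all its components are. This gives all the stated properties. $\square$
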